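\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\large\bf Cellularity of the isentropes of real polynomials}

\vskip 0.4cm
Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
Suppose that all we know about a polynomial map of the interval is its topological entropy. What is the shape of the set of polynomials that fit this information? For polynomials with only real critical points these sets, the isentropes, are known to be connected. Milnor and Tresser proved that they are cellular in degree three and asked whether this holds in every degree. We show that it does. The main step is to prove that the polynomials whose entropy lies in a given open interval form a contractible space. The proof uses pieces indexed by finite sets of symbol strings, each of which is a retract of a convex polytope. It does not use quasisymmetric rigidity.

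\section{Introduction}

\emph{Topological entropy} summarizes a dynamical system by a single number. For a piecewise monotone map of an interval it is the exponential growth rate of the number of monotone branches of the iterates. What this summary forgets is described by its level sets, which are called \emph{isentropes}.

Milnor \cite{Mi} conjectured that isentropes are connected in families of real polynomials with only real critical points. The quadratic case is classical \cite{MTh}. Milnor and Tresser settled the cubic case and deduced, by a planar argument, that cubic isentropes are cellular \cite[Corollary 9.5]{MT}. In the introduction to that paper they asked whether isentropes are contractible, or cellular, in every degree. Connectedness in all degrees was proved by Bruin and van Strien \cite{BvS}, and for more general families by Kozlovski \cite{Ko}. Both proofs depend on the rigidity theorem of \cite{KSS}. In degree four and higher we know of no earlier result that goes further, not even one showing that the first \v{C}ech cohomology of an isentrope vanishes. In this paper we answer the cellularity question affirmatively.

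Our plan comes from Cyranka, Mischaikow and Weibel \cite{CMW}, who studied a different summary, the persistence diagram of a finite sequence. They cover each component of a preimage by convex polytopes, which are defined by order relations with the critical values and indexed by a poset of symbol strings. Intersections of these polytopes are again of the same kind, so contractibility becomes a question about the poset. We build such a cover for entropy, with itineraries as the strings. Two new difficulties arise. The pieces are no longer convex. Moreover, they only certify lower bounds on entropy, so upper bounds have to be obtained by removing pieces.

We now fix notation. Let $d\ge2$ and $b=d-1$, and let $\eps_1,\dots,\eps_d$ be an alternating sequence of signs $\pm1$. Set $v_0=(1-\eps_1)/2$ and $v_d=(1+\eps_d)/2$.

\begin{definition}
The family $\cP$ consists of the real polynomials $f$ of degree $d$, with leading coefficient of sign $\eps_d$, such that
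\[
f([0,1])\subset[0,1],\qquad f(0)=v_0,\qquad f(1)=v_d,
\]
and whose critical points, listed with multiplicity, satisfy $0\le c_1\le\dots\le c_b\le1$. If $d$ is even we also include the constant map $v_0$.
\end{definition}

This is the compact family of \cite{MT}. The \emph{critical value sequence} of $f$ is $v=(v_1,\dots,v_b)$, where $v_j=f(c_j)$. The map $f\mapsto v$ is a homeomorphism from $\cP$ onto the convex polytope
\[
V=\{v\in[0,1]^b:\ \eps_a(v_a-v_{a-1})\ge0\text{ for }1\le a\le d\};
\]
see \cite[\S3]{MT}, and \cite{EY} for multiple critical points. We write $f_v$ for the polynomial with critical value sequence $v$, and we identify $\cP$ with $V\subset\R^b$. The entropy of $f$ on $[0,1]$ defines a continuous surjection
\[
h\colon\cP\to[0,\log d]
\]
\cite[\S4]{MT}. For an interval $\Lambda$ we write $\cP_\Lambda=h^{-1}(\Lambda)$.

\begin{definition}
A compact subset of $\R^b$ is \emph{cellular} if it is the intersection of a sequence of closed topological $b$-cells, each lying in the interior of the one before.
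\end{definition}

Our result is the following.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset[0,\log d]$ be a nonempty interval.
\begin{enumerate}
\item[(a)] If $\Lambda$ is open in $[0,\log d]$, then $\cP_\Lambda$ is contractible.
\item[(b)] If $\Lambda$ is closed, then $\cP_\Lambda$ is a cellular subset of $\R^{d-1}$.
\end{enumerate}
In particular, every isentrope is cellular.
\end{theorem}

Thus an isentrope is connected and has the \v{C}ech cohomology of a point. If its entropy lies strictly between $0$ and $\log d$, it divides $\cP$ into two contractible parts.

Section \ref{sec:patterns} introduces patterns, which index the pieces, and Section \ref{sec:polytopes} attaches a convex polytope to each of them. In Section \ref{sec:horseshoes} we show that the pieces detect every strict lower bound on entropy. In Section \ref{sec:contract} we retract each polytope onto its piece and prove part (a). Part (b) is deduced in Section \ref{sec:cells}.

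One should not expect a straight-line homotopy in $V$ to prove the theorem. Entropy is in general not a monotone function of a single critical value, and for $d\ge5$ there are isentropes that are not locally connected \cite{BvS2}.

\subsection{Acknowledgements}

Besides the plan of \cite{CMW}, several ideas are borrowed. The partial order on critical data is that of the stunted sawtooth family, whose isentropes were shown to be contractible in \cite{MT}. The pullback of a finite configuration is due to Thurston, and the pole count in Lemma \ref{lem:decrease} follows Douady and Hubbard \cite{DH}. Estimates that keep the real pullback away from collisions, like Lemma \ref{lem:gaps}, go back to \cite[II.4]{MS}; see \cite{vS} for a recent version. Our pieces are real analogues of Epstein's deformation spaces, for which see \cite{HK}. The new ingredients are the transport of the unmarked critical values by Teichm\"uller maps, which turns the pullback into a retraction, and the removal procedure of Proposition \ref{prop:remove}.

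\section{Invariants for a fixed entropy bound}

A lower bound on entropy can be certified by finitely many orbits. We describe such a certificate in two stages: a pattern records the itineraries of the orbits, and a polytope records their possible positions.

\subsection{Strings}

Let $f\in\cP$ be nonconstant, and set $c_0=0$ and $c_d=1$. The \emph{laps} of $f$ are the intervals $I_a=[c_{a-1},c_a]$, $1\le a\le d$. A lap may be a single point. Otherwise $f$ is strictly increasing on $I_a$ if $\eps_a=1$, and strictly decreasing if $\eps_a=-1$.

We call an index $j\in\{1,\dots,b\}$ a \emph{maximum} if $\eps_j=1$ and a \emph{minimum} if $\eps_j=-1$. For two elements of an ordered set, we say that $\xi$ is \emph{beyond} $\xi'$ \emph{at} $j$ if $j$ is a maximum and $\xi>\xi'$, or $j$ is a minimum and $\xi<\xi'$.

A \emph{string} is an infinite word $s=s_0s_1\cdots$ in the letters $1,\dots,d$, and $\sigma s=s_1s_2\cdots$ is its shift. If $s\ne s'$, let $k(s,s')$ be the first position $k$ at which they differ. We declare
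\[
s<s'\quad\text{if}\quad \eps_{s_0}\cdots\eps_{s_{k-1}}(s'_k-s_k)>0.
\]
This is a total order. On the strings beginning with $a$, the shift preserves the order if $\eps_a=1$ and reverses it otherwise. There is a least string $o^-$, which begins with $1$, and a greatest string $o^+$, which begins with $d$. The shift acts on $\{o^-,o^+\}$ as $f$ acts on $\{0,1\}$.

A point $x$ \emph{follows} a finite or infinite word $s$ if $f^i(x)\in I_{s_i}$ for every position $i$. The points that follow a word of length $n$ form an interval, possibly empty or degenerate, on which $f^n$ is injective. We call $x$ \emph{regular} if its forward orbit contains no critical point. A regular point follows exactly one string, and the order was chosen so that
\begin{equation}\label{eq:order}
\text{if regular points $x,x'$ follow strings $s<s'$, then $x<x'$.}
\end{equation}

\begin{lemma}\label{lem:schwarz}
Let $N\subset\R$ be a bounded open interval and let $G\colon N\to N$ be a smooth branch of the inverse of $f^n$, where $n\ge1$. Then $G$ extends to a holomorphic self-map of $\Omega=\C\setminus(\R\setminus N)$ whose derivative has hyperbolic norm less than $1$ at every point. In particular $G$ has at most one fixed point, and $|G'|<1$ there.
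\end{lemma}

\begin{proof}
The critical values of $f^n$ are real, so $G$ continues analytically to both open half-planes. It takes nonreal values there because $f^n$ is real. If $G(\Omega)=\Omega$, then $f^n$ would be injective on $\Omega$, which is impossible as $d\ge2$. The Schwarz--Pick lemma now applies.
\end{proof}

\subsection{Patterns}\label{sec:patterns}

\begin{definition}\label{def:pattern}
A \emph{pattern} $p=(A,z)$ consists of a finite set $A$ of strings, with $\sigma(A)\subset A$ and $o^\pm\notin A$, together with a subset $D\subset\{1,\dots,b\}$ and strings $z_j\in A$ for $j\in D$. We require:
\begin{enumerate}
\item[(i)] if $s\in A$ begins with $a$, and $j\in\{a-1,a\}\cap\{1,\dots,b\}$, then $j\in D$ and $z_j$ is beyond $\sigma s$ at $j$;
\item[(ii)] if $A\ne\emptyset$, then $\max A$ lies in $\sigma(A)$ or equals $z_j$ for some maximum $j$, and $\min A$ lies in $\sigma(A)$ or equals $z_j$ for some minimum $j$.
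\end{enumerate}
\end{definition}

The \emph{join} of $p=(A,z)$ and $p'=(A',z')$ is the pattern $p\vee p'$ with strings $A\cup A'$ and indices $D\cup D'$. Where $z_j$ and $z'_j$ are both defined and differ, it keeps the one that is beyond the other at $j$. Conditions (i) and (ii) clearly pass to joins.

An index $j\in D$ is \emph{exposed} if $j$ is a maximum and $z_j=\max A$, or $j$ is a minimum and $z_j=\min A$. A subset $S\subset D$ is \emph{compatible} if there is no pair $j,j+1\in S$ for which $z_{j+1}$ is beyond $z_j$ at $j$. It is immediate that
\begin{equation}\label{eq:cone}
\text{a compatible set remains compatible when an exposed index is added.}
\end{equation}

\begin{lemma}\label{lem:exposed}
Every nonempty pattern has an exposed index.
\end{lemma}

\begin{proof}
Suppose not, and let $\alpha=\min A$ and $\omega=\max A$. By (ii) there are letters $a,a'$ such that the strings $a\omega$ and $a'\alpha$ belong to $A$. By (i), neither $a-1$ nor $a$ is a maximum, since the corresponding $z_j$ would exceed $\omega$. Likewise neither $a'-1$ nor $a'$ is a minimum. This leaves two cases.

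In the first case $\eps_1=\eps_d=1$, $a=d$ and $a'=1$. Since $d\omega\le\omega$, the string $\omega$ begins with $d$ and $\omega\le\sigma\omega$. Hence $\sigma\omega=\omega$ and $\omega=ddd\cdots=o^+$.

In the second case $\eps_1=\eps_d=-1$, $a=1$ and $a'=d$. Since $\alpha\le1\omega$, the string $\alpha$ begins with $1$ and $\sigma\alpha\ge\omega$. Hence $\alpha=1\omega$, and in the same way $\omega=d\alpha$. Therefore $\alpha=1d1d\cdots=o^-$.

Both conclusions contradict $o^\pm\notin A$.
\end{proof}

\begin{definition}
Let $p=(A,z)$ be a nonempty pattern. A \emph{marking} of $p$ by a nonconstant $f=f_v$ is a strictly increasing map $y\colon A\to(0,1)$ such that $y(s)\in I_{s_0}$ and $f(y(s))=y(\sigma s)$ for all $s\in A$, and
\begin{equation}\label{eq:ineq}
\eps_j\bigl(v_j-y(z_j)\bigr)\ge0\qquad\text{for all }j\in D.
\end{equation}
The \emph{piece} $U(p)\subset\cP$ is the set of polynomials that admit a marking of $p$. We write $U^+(p)$ for the subset on which all the inequalities \eqref{eq:ineq} are strict. For $S\subset D$, the \emph{face} $F(p,S)$ is the subset on which equality holds for all $j\in S$. For the empty pattern we set $U(p)=F(p,\emptyset)=\cP$.
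\end{definition}

\begin{example}
Take the family $f(x)=\lambda x(1-x)$, so that $d=2$ and $\eps_1=1$. Let $A=\{1222\cdots,\ 222\cdots,\ 21222\cdots\}$ and $z_1=21222\cdots$. Then $U(p)$ is the interval $[\lambda_0,4]$, where $\lambda_0\approx3.6786$ is the parameter at which $f^3(c_1)$ first lands on the orientation-reversing fixed point. The face $F(p,\{1\})$ is the point $\lambda_0$.
\end{example}

For a strictly increasing $y\colon A\to(0,1)$ and $s\in A$, let $N(s)$ be the component of $(0,1)\setminus y(A\setminus\{s\})$ that contains $y(s)$. If $y$ and $v\in V$ satisfy \eqref{eq:ineq}, then
\begin{equation}\label{eq:between}
N(\sigma s)\text{ lies strictly between $v_{a-1}$ and $v_a$ whenever $s\in A$ begins with $a$.}
\end{equation}
Indeed, the upper end of the lap image is either the boundary value $1$, or a value $v_j\ge y(z_j)$ with $z_j>\sigma s$. The lower end is treated in the same way.

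\begin{lemma}\label{lem:marking}
Markings are unique, and the marked points are regular. The set $U^+(p)$ is open in $\cP$. Moreover $U(p)\cap U(p')=U(p\vee p')$, and the marking of $p\vee p'$ extends those of $p$ and $p'$.
\end{lemma}

\begin{proof}
Let $y$ be a marking of $p$ by $f$, and let $s\in A$ begin with $a$. By \eqref{eq:between}, the point $y(s)$ is interior to $I_a$. Thus all marked points are regular, and $y(s)$ follows $s$.

Also by \eqref{eq:between}, the inverse $g_s$ of $f|I_a$ is defined and smooth on $N(\sigma s)$. If $g_s(N(\sigma s))$ contains a marked point $y(s')$, then $s'$ begins with $a$ and $\sigma s'=\sigma s$, so $s'=s$. Hence $g_s(N(\sigma s))\subset N(s)$. When $s$ has period $n$, we may therefore apply Lemma \ref{lem:schwarz} to
\[
G=g_s\circ g_{\sigma s}\circ\dots\circ g_{\sigma^{n-1}s}\colon N(s)\to N(s).
\]
It shows that $y(s)$ is the only fixed point of $G$, and is a repelling periodic point of $f$.

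Now let $y'$ be a marking of $p'$ by the same $f$. For $s\in A\cap A'$ we have $y'(s)\in N(s)$ by \eqref{eq:order}. If $s$ is periodic, it follows that $y'(s)$ is fixed by $G$, so $y'(s)=y(s)$. Every string of $A$ is eventually periodic and $f$ is injective on laps, so $y=y'$ on all of $A\cap A'$. Taking $p'=p$ gives uniqueness. In general, $y\cup y'$ is strictly increasing by \eqref{eq:order} and is a marking of $p\vee p'$. Conversely, a marking of $p\vee p'$ restricts to markings of $p$ and $p'$.

Finally, repelling cycles and their noncritical preimages persist under small perturbations of $f$, and so do strict inequalities. Hence $U^+(p)$ is open.
\end{proof}

\subsection{The polytopes}\label{sec:polytopes}

Fix a nonempty pattern $p=(A,z)$. We obtain a convex set by keeping the order relations in the definition of a marking and dropping the equations $f(y(s))=y(\sigma s)$.

Let $\hat A=A\cup\{o^-,o^+\}$, and extend every $y\in\R^A$ by $y(o^-)=0$ and $y(o^+)=1$. Since $\cP$ is compact, there is a constant $C\ge1$ that bounds $|f'|$ and $|f''|$ on $[0,1]$ for all $f\in\cP$. We measure the smallest gap of $y$ by
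\[
m(y)=\min\bigl\{(2C)^{k(s,s')}\bigl(y(s')-y(s)\bigr):\ s<s'\text{ in }\hat A\bigr\}.
\]
Note that $m(y)\le1$, and that $m(y)>0$ exactly when $y$ is strictly increasing on $\hat A$. For $S\subset D$ and $r>0$, set
\[
T_r(p,S)=\{(y,v)\in\R^A\times V:\ m(y)\ge r\text{ and \eqref{eq:ineq} holds, with equality for }j\in S\}.
\]
Because $m$ is a minimum of affine functions, $T_r(p,S)$ is a compact convex polytope.

If $S$ is not compatible, the inequalities defining $V$ show that $T_r(p,S)$ and $F(p,S)$ are empty. If $S$ is compatible, then $T_r(p,S)$ is nonempty for all small $r$. To see this, take any strictly increasing $y$, and put $v_j=y(z_j)$ for $j\in S$, $v_j=1$ at the other maxima, and $v_j=0$ at the other minima.

Let $(y,v)\in T_r(p,S)$. By \eqref{eq:between}, $f_v$ is nonconstant, and for each $s\in A$ there is a unique point $y^*(s)$ in the interior of the lap $I_{s_0}$ of $f_v$ with
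\[
f_v(y^*(s))=y(\sigma s).
\]
This equation also holds for $s=o^\pm$. We call $y^*$ the \emph{pullback}. It is strictly increasing on $\hat A$ and depends continuously on $(y,v)$. Clearly $y$ is a marking by $f_v$ if and only if $y^*=y$.

\begin{lemma}\label{lem:gaps}
There is a constant $\gamma\in(0,1]$, depending only on $A$ and $C$, such that
\[
m(y^*)\ge\min\bigl\{2m(y),\ \gamma\sqrt{m(y)}\bigr\}.
\]
Consequently $m(y^*)\ge r$ whenever $m(y)\ge r$ and $r\le\gamma^2$, and every marking satisfies $m(y)\ge\gamma^2$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the largest value of $k(s,s')$ on $\hat A$, and put $\gamma=(C(2C)^\kappa)^{-1/2}$. Take distinct $s,s'\in\hat A$, and write $k=k(s,s')$.

If $k\ge1$, then $k(\sigma s,\sigma s')=k-1$, and the bound on $f_v'$ gives
\[
(2C)^k\,|y^*(s)-y^*(s')|\ge2\,(2C)^{k-1}|y(\sigma s)-y(\sigma s')|\ge2m(y).
\]

Suppose that $k=0$. If $\{s,s'\}=\{o^-,o^+\}$, the gap is $1\ge\gamma\sqrt{m(y)}$. Otherwise we may assume that $s\in A$. Since $s'$ begins with a different letter, some critical endpoint $c_j$ of the lap $I_{s_0}$ lies between $y^*(s)$ and $y^*(s')$. By condition (i), the inequality \eqref{eq:ineq} and Taylor's formula at $c_j$,
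\[
(2C)^{-\kappa}m(y)\le|y(z_j)-y(\sigma s)|\le|v_j-y(\sigma s)|\le C\,|c_j-y^*(s)|^2.
\]
Hence $|y^*(s)-y^*(s')|\ge\gamma\sqrt{m(y)}$.
\end{proof}

\subsection{Realization of horseshoes}\label{sec:horseshoes}

A \emph{$\nu$-horseshoe} for a continuous interval map $g$ is a collection of $\nu$ disjoint nondegenerate closed intervals, each of whose images under $g$ contains all of them. If $f^n$ has a $\nu$-horseshoe, then $h(f)\ge\frac1n\log\nu$. Conversely, a theorem of Misiurewicz says that if $h(f)>t\ge0$, then some iterate $f^n$ has a $\nu$-horseshoe with $\frac1n\log\nu>t$. See \cite[Chapter 4]{Ru} for both facts.

\begin{proposition}\label{prop:cover}
If $f\in\cP$ and $h(f)>t\ge0$, then there is a nonempty pattern $p$ such that $f\in U^+(p)$ and $h>t$ on $U(p)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a horseshoe without critical points.}
Take a $\nu$-horseshoe for $f^{n_0}$ with $\frac1{n_0}\log\nu>t$, and let $L$ be its convex hull. In the usual way we choose, for each word $w$ in $\nu$ letters, a closed interval $L_w\subset L$ that $f^{n_0|w|}$ maps onto $L$. We do this so that $L_{ww'}\subset L_w$ and distinct words of equal length give disjoint intervals.

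Let $l$ be large, let $n=n_0l$, and let $k$ be the least integer with $\nu^k>bn$. Then $k/l\to0$ as $l\to\infty$. Since $f^n$ has at most $bn$ critical values, some $J=L_w$ with $|w|=k$ contains none of them. Each of the $\nu^{l-k}$ intervals $L_{ww'}$ with $|ww'|=l$ contains an interval that $f^n$ maps onto $J$, necessarily without critical points. Writing $\nu^{l-k}=M+2$, we obtain disjoint intervals
\[
J_0<J_1<\dots<J_{M+1}
\]
in $J$, each mapped diffeomorphically onto $J$ by $f^n$. For large $l$ we have $M\ge5$ and $\frac1n\log(M-4)>t$.

The points of $J_i$ follow exactly one word $B_i$ of length $n$, which we call a \emph{block}. The blocks are distinct, because $f^n$ is injective on the points following a given block. By a \emph{suffix} we mean a nonempty terminal segment of one of $B_1,\dots,B_M$, possibly the whole block.

We claim that a string $B_{i_0}B_{i_1}\cdots$ with all $i_r\in\{1,\dots,M\}$ is followed by exactly one point. If $x$ follows it, then $f^n(x)$ follows $B_{i_1}$, so it lies between $J_0$ and $J_{M+1}$ and hence in $J$. Therefore $x\in J_{i_0}$, and likewise $f^{rn}(x)\in J_{i_r}$ for every $r$. By Lemma \ref{lem:schwarz}, the inverse branches $J\to J_i$ for $1\le i\le M$ are uniform contractions in the hyperbolic metric on the convex hull of $J_1\cup\dots\cup J_M$. So there is exactly one such $x$, and it is regular. The same conclusion holds if a suffix $u$ is placed in front of the string, since $f^{|u|}$ is injective on the points following $u$. By \eqref{eq:order}, strings beginning with $B_i$ precede those beginning with $B_{i'}$ when $1\le i<i'\le M$.

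\emph{Step 2: the pattern.}
Let $X$ be the set of infinite concatenations of $B_2,\dots,B_{M-1}$. Choose eventually periodic strings
\[
\lambda_1<\dots<\lambda_n\ \text{ in }B_1X,\qquad \rho_1>\dots>\rho_n\ \text{ in }B_MX.
\]
Every string of $X$ lies strictly between $\lambda_n$ and $\rho_n$. With $u$ ranging over all suffixes, define
\[
E=\{u\lambda_{|u|},\ u\rho_{|u|}\},\qquad
Y=\bigl\{uw:\ w\in X,\text{ or }w\in\{\lambda_i,\rho_i\}\text{ for some }i>|u|\bigr\}.
\]
The set $Y$ contains $X$ and all the $\lambda_i$ and $\rho_i$, as one sees by taking $u$ to be a whole block. It follows that $\sigma(E\cup Y)\subset Y$. Each $uw\in Y$ lies strictly between the two strings $u\lambda_{|u|}$ and $u\rho_{|u|}$ of $E$. All three begin with the same letter, so the same relation holds after one shift. In particular $o^\pm\notin Y$.

Let $D$ be the set of $j\in\{1,\dots,b\}$ such that some $e\in E$ begins with $j$ or $j+1$. Among the shifts $\sigma e$ of these strings, let $z_j$ be the greatest if $j$ is a maximum and the least if $j$ is a minimum. Let $A\subset Y$ be the union of the forward orbits of the $z_j$ and of the periodic strings
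\[
\alpha_i=(B_iB_2)^\infty,\qquad\beta_i=(B_iB_{M-1})^\infty\qquad(2\le i\le M-1).
\]
Then $A$ is finite, and the previous paragraph gives condition (i) of Definition \ref{def:pattern}.

Let $y(s)$ be the point following $s$. By \eqref{eq:order}, $y$ is strictly increasing, and it takes values in $(0,1)$ because each string of $A$ lies between two strings of $E$. Each $y(z_j)$ is the image of a noncritical point of $I_j\cup I_{j+1}$. Therefore \eqref{eq:ineq} holds strictly.

To arrange condition (ii), suppose that $\max A$ violates it. Then $\max A\notin\sigma(A)$, so we can delete it from $A$. If it equals some $z_j$, then $j$ is a minimum, and by (i) no string of $A$ begins with $j$ or $j+1$. So we can also delete $j$ from $D$. We treat $\min A$ in the same way and repeat until (ii) holds. No periodic string is ever deleted. The result is a pattern $p$ with $f\in U^+(p)$.

\emph{Step 3: the entropy bound.}
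Let $g\in U(p)$, with marking $y$. The intervals $L'_i$ with endpoints $y(\alpha_i)$ and $y(\beta_i)$ are nondegenerate and disjoint. The image $g^n(L'_i)$ contains the marked points of $(B_2B_i)^\infty$ and $(B_{M-1}B_i)^\infty$, so it contains $L'_3,\dots,L'_{M-2}$. These intervals form an $(M-4)$-horseshoe for $g^n$, and hence $h(g)>t$.
\end{proof}

\section{Contractibility}\label{sec:contract}

We first construct a self-map of each polytope whose fixed points are the markings. Let $\cH$ be the set of quasiconformal homeomorphisms of $\C$ that fix $0$ and $1$ and commute with complex conjugation. They are increasing on $\R$.

Fix a nonempty pattern, and let $y,y'$ be strictly increasing on $\hat A$. The elements of $\cH$ that carry $y$ to $y'$ preserve both half-planes, so they lie in a single isotopy class relative to $y(\hat A)\cup\{\infty\}$. We use Teichm\"uller's existence and uniqueness theorems \cite{Hu} in the following form.

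\begin{quote}
The isotopy class contains a unique map $\varphi_{y,y'}$ of least dilatation $K(y,y')$. If $K(y,y')=1$, it is the identity. Otherwise its Beltrami coefficient is a positive constant times $\bar q/|q|$, where $q$ is a nonzero rational quadratic differential whose poles are simple and lie in $y(\hat A)\cup\{\infty\}$. The map determines $q$ up to a positive factor.
\end{quote}

By uniqueness, $\varphi_{y,y'}$ commutes with conjugation and so belongs to $\cH$. The function $K$ is continuous, since nearby configurations are related by elements of $\cH$ with dilatation near $1$. The elements of $\cH$ with dilatation at most a given bound form a compact family. Together with uniqueness, this shows that $\varphi_{y,y'}$ is continuous in $(y,y')$, uniformly on compact sets.

\begin{definition}
Let $S$ be compatible, and choose $r\le\gamma^2$ so small that $T=T_r(p,S)$ is nonempty. For $x=(y,v)\in T$, put $\varphi_x=\varphi_{y,y^*}$ and $K(x)=K(y,y^*)$, and define
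\[
\Theta(x)=\bigl(y^*,\ \varphi_x(v_1),\dots,\varphi_x(v_b)\bigr).
\]
\end{definition}

Thus $\Theta$ pulls back the marked points and lets the extremal map carry the critical values along. Since $\varphi_x$ is increasing and sends $y$ to $y^*$, it preserves all the order relations and equalities that define $T$. By Lemma \ref{lem:gaps}, $m(y^*)\ge r$. Hence $\Theta$ is a continuous map from $T$ to itself. The conditions $\Theta(x)=x$, $y^*=y$ and $K(x)=1$ are equivalent.

\begin{lemma}\label{lem:decrease}
We have $K(\Theta x)\le K(x)$ for all $x\in T$. If $K(x)>1$, then $K(\Theta^{|A|}x)<K(x)$.
\end{lemma}

\begin{proof}
Write $x=(y,v)$, $f=f_v$ and $\varphi=\varphi_x$. By the measurable Riemann mapping theorem there is a $\psi\in\cH$ with the same Beltrami coefficient as $\varphi\circ f$. Its dilatation is $K(x)$. The map
\[
g=\varphi\circ f\circ\psi^{-1}
\]
is holomorphic, so it is a real polynomial of degree $d$. It belongs to $\cP$, its critical points are the $\psi(c_j)$, and its critical values are the $\varphi(v_j)$. Thus $g$ is the polynomial attached to $\Theta x$.

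For $s\in A$, the point $\psi(y^*(s))$ lies in lap $s_0$ of $g$, and $g$ sends it to $\varphi(y(\sigma s))=y^*(\sigma s)$. So $\psi$ carries $y^*$ to the pullback associated with $\Theta x$. This proves $K(\Theta x)\le K(x)$.

Suppose that $K(\Theta x)=K(x)>1$. Then $\psi=\varphi_{\Theta x}$ by uniqueness. If $q$ is the quadratic differential of $\varphi_x$, it follows that the quadratic differential of $\varphi_{\Theta x}$ is a positive multiple of $f^*q$. A nonzero quadratic differential on the sphere with only simple poles has at least four of them, so $q$ has $n\ge3$ finite poles. Every noncritical preimage of one of these is a pole of $f^*q$. Critical points account for at most $2b$ of the $dn$ preimages counted with multiplicity. Hence the number of finite poles of $f^*q$ is at least
\[
dn-2b=n+b(n-2)>n.
\]
So the number of finite poles increases at every step at which $K$ stays constant. That number is always between $3$ and $|A|+2$, so there cannot be $|A|$ such steps in a row.
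\end{proof}

We will use some standard topology. Finitely many compact semialgebraic sets can be triangulated simultaneously \cite[Theorem 9.2.1]{BCR}. Hence each of them is a neighborhood retract, and if one contractible set of this kind lies in another, it is a strong deformation retract of it. The nerve theorem \cite[Theorem 10.6]{Bj} also applies: if every nonempty intersection of members of a finite family of such sets is contractible, then their union is homotopy equivalent to the nerve.

\begin{theorem}\label{thm:face}
Every face $F(p,S)$ is compact and semialgebraic. It is contractible if $S$ is compatible, and empty otherwise. In particular, every piece $U(p)$ is contractible.
\end{theorem}

\begin{proof}
We may assume that $p$ is nonempty and $S$ is compatible. Let $Z\subset T$ be the fixed set of $\Theta$. By Lemmas \ref{lem:gaps} and \ref{lem:marking}, the projection $(y,v)\mapsto v$ is a continuous bijection from the compact set $Z$ onto $F(p,S)$, and hence a homeomorphism. Both sets are semialgebraic, since the coefficients and critical points of $f_v$ are semialgebraic functions of $v$.

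The set $Z'=\bigcap_n\Theta^n(T)$ is nonempty and compact, contains $Z$, and satisfies $\Theta(Z')=Z'$. The maximum of $K$ on $Z'$ is therefore attained at a point $\Theta^{|A|}x$ with $x\in Z'$. By Lemma \ref{lem:decrease}, this maximum is $1$. Thus $Z'=Z$.

Let $\rho$ be a retraction onto $Z$ from a neighborhood of $Z$ in $T$. For large $n$ this neighborhood contains $\Theta^n(T)$, and then $\rho\circ\Theta^n$ retracts $T$ onto $Z$. A retract of a nonempty convex set is contractible.
\end{proof}

By Whitehead's theorem, a nonempty open subset of $\cP$ is contractible as soon as each of its compact subsets lies in a contractible subset of it.

\begin{corollary}\label{cor:super}
For $0\le t<\log d$, the set $\{h>t\}\subset\cP$ is contractible.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:cover}, any compact subset is covered by finitely many open sets $U^+(p_i)$ with $U(p_i)\subset\{h>t\}$. Every intersection of the $U(p_i)$ is the piece of a join, so it is nonempty and contractible. The nerve is a simplex, and hence $\bigcup U(p_i)$ is contractible.
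\end{proof}

To impose an upper bound on entropy we remove pieces, and the order of removal matters. We use superscripts and subscripts to indicate the pattern to which $z_j$, $A$ and $D$ belong. Say that $q$ \emph{dominates} $p$ if some $j\in D_q$ is exposed for $p\vee q$ and satisfies $z^{p\vee q}_j=z^q_j$. This means that $z_j^q$ is the greatest string of $A_p\cup A_q$ for some maximum $j$, or the least for some minimum $j$. So if $q$ dominates $p\vee p'$, then it dominates $p$.

\begin{proposition}\label{prop:remove}
Let $F=F(p,S)$ be a nonempty face. Let $q_1,\dots,q_k$ be patterns such that each $q_i$ dominates $p\vee q_1\vee\dots\vee q_{i-1}$. Then there is a strong deformation retraction of $F$ onto
\[
F\setminus\bigl(U^+(q_1)\cup\dots\cup U^+(q_k)\bigr)
\]
under which every point that moves stays in $\bigcup U(q_i)$. In particular, this subset is nonempty and contractible.
\end{proposition}

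\begin{proof}
We use induction on $k$, for all faces at once. The case $k=0$ is Theorem \ref{thm:face}. Put
\[
q=q_1,\qquad p'=p\vee q,\qquad W=U^+(q_2)\cup\dots\cup U^+(q_k).
\]
The inductive hypothesis applies to the list $q_2,\dots,q_k$ and to every nonempty face of $p$ or of $p'$. It gives a deformation of $F$ onto $F\setminus W$. If $F$ does not meet $U^+(q)$, we are done.

Suppose that it does. Looking at the marking of a point of $F\cap U^+(q)$, we see that $z^p_j$ is beyond $z_j^q$ for each $j\in S\cap D_q$. Hence $z_j^{p'}=z_j^p$ for all $j\in S$. By Lemma \ref{lem:marking},
\[
F\cap U(q)=F(p',S),
\]
and in particular $S$ is compatible for $p'$. Let $D'=\{j\in D_q:z_j^{p'}=z_j^q\}$. On $U(p')$, the equality $v_j=y(z_j^q)$ can hold only if $j\in D'$. Therefore
\[
F\cap\bigl(U(q)\setminus U^+(q)\bigr)=\bigcup_{j\in D'}F(p',S\cup\{j\}).
\]

Set $Q=F(p',S)\setminus W$, and let $Q_0\subset Q$ be the union of the sets $Q_j=F(p',S\cup\{j\})\setminus W$ for $j\in D'$. All of these sets are compact and semialgebraic, and $Q$ is contractible by induction. For a nonempty $S'\subset D'$ we have
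\[
\bigcap_{j\in S'}Q_j=F(p',S\cup S')\setminus W.
\]
By induction this is nonempty and contractible if $S\cup S'$ is compatible for $p'$, and otherwise it is empty. Since $q$ dominates $p$, the set $D'$ contains an index that is exposed for $p'$. By \eqref{eq:cone}, the nerve of the $Q_j$ is a cone with that index as its apex. Thus $Q_0$ is contractible, and so it is a strong deformation retract of $Q$.

The space $F\setminus W$ is the union of the closed sets $Q$ and $F\setminus(W\cup U^+(q))$, whose intersection is $Q_0$. Extending the deformation of $Q$ by the identity, we deform $F\setminus W$ onto $F\setminus(W\cup U^+(q))$, moving points only inside $U(q)$. Concatenating the two deformations completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $O\subset\cP$ be the set of maps whose entropy lies in $\Lambda$ or above it. Either $O=\cP$, or $O$ is one of the sets in Corollary \ref{cor:super}. In both cases $O$ is contractible. If $\log d\in\Lambda$, then $\cP_\Lambda=O$.

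Otherwise let $t_1=\sup\Lambda$, which is not in $\Lambda$. Let $\Gamma\subset\cP_\Lambda$ be nonempty and compact, and let $t_0<t_1$ be the maximum of $h$ on $\Gamma$. By Proposition \ref{prop:cover}, the compact set $\{h\ge t_1\}$ is covered by finitely many sets $U^+(q_i)$ with $U(q_i)\subset\{h>t_0\}\subset O$. If $W$ is their union, then
\[
\Gamma\subset O\setminus W\subset\cP_\Lambda.
\]

We order the $q_i$ as follows. By Lemma \ref{lem:exposed}, their join has an exposed index $j$. We put last a pattern that supplies the string $z_j$ of the join, and repeat with the remaining patterns. Each $q_i$ then dominates the join of its predecessors.

Now apply Proposition \ref{prop:remove} with $p$ empty and $F=\cP$. The resulting deformation moves points only inside $O$, so it restricts to a deformation retraction of $O$ onto $O\setminus W$. Hence $O\setminus W$ is contractible. As $\Gamma$ was arbitrary, $\cP_\Lambda$ is contractible.
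\end{proof}

Bruin and van Strien \cite{BvS} work in the subfamily $\cP^\circ$ of maps whose critical points are distinct and lie in $(0,1)$. It is a convex subset of $V$ that contains the interior of $V$.

\begin{corollary}
If $\Lambda$ is a nonempty interval that is open in $[0,\log d]$, then $\cP_\Lambda\cap\cP^\circ$ is contractible.
\end{corollary}

\begin{proof}
A map of a sphere into $\cP_\Lambda\cap\cP^\circ$ extends to a map of a ball into $\cP_\Lambda$. Push the extension a short distance linearly toward an interior point of $V$. The result lies in $\cP_\Lambda\cap\cP^\circ$, and so does the homotopy traced by the sphere. The same push shows that the set is nonempty. It is open in a convex set, so Whitehead's theorem applies.
\end{proof}

\section{Existence of cell neighborhoods}\label{sec:cells}

A compact set $X\subset\R^b$ is \emph{cell-like} if it is nonempty and can be contracted to a point inside each of its neighborhoods. Such a set has the \v{C}ech cohomology of a point. When $b\ge3$ a cell-like set may fail to be cellular, because it may be wildly embedded. We rule this out with the following criterion. It is due to McMillan \cite{Mc} for $b\ne4$ (see \cite{La} for the statement for cell-like sets), and to Freedman \cite[Theorem 1.11]{Fr} for $b=4$.

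\begin{theorem}\label{thm:criterion}
Let $b\ge3$ and let $X\subset\R^b$ be cell-like. Suppose that every neighborhood $N$ of $X$ contains a neighborhood $N'$ of $X$ such that every loop in $N'\setminus X$ is null-homotopic in $N\setminus X$. Then $X$ is cellular.
\end{theorem}

Fix $\Lambda=[t_1,t_2]\subset[0,\log d]$, allowing $t_1=t_2$, and let $X=\cP_\Lambda$. Let $\pi\colon\R^b\to V$ be the nearest-point projection, and set
\[
H(x)=h(\pi(x)),\qquad \delta(x)=|x-\pi(x)|.
\]
The map $\pi$ is constant on the segment from $x$ to $\pi(x)$. So for an open interval $\Lambda'\subset\R$ and $0<\eta\le\infty$, the open set $\{H\in\Lambda',\ \delta<\eta\}$ deformation retracts onto $\cP_{\Lambda'}$. By Theorem \ref{thm:main}(a),
\begin{equation}\label{eq:bands}
\{H\in\Lambda',\ \delta<\eta\}\ \text{ is contractible or empty.}
\end{equation}
In particular the sets
\[
N_\eta=\{t_1-\eta<H<t_2+\eta,\ \delta<\eta\}\qquad(0<\eta<\infty)
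\]
are contractible. By compactness they form a neighborhood basis of $X$, so $X$ is cell-like.

\begin{lemma}\label{lem:loops}
If $b\ge3$, then every loop in $N_\eta\setminus X$ is null-homotopic in $N_\eta\setminus X$.
\end{lemma}

\begin{proof}
We first show that $\R^b\setminus X$ is simply connected. By Alexander duality it is connected and its first homology vanishes. It is the union of the three open sets
\[
\R^b\setminus V,\qquad\{H<t_1\},\qquad\{H>t_2\}.
\]
The first is simply connected because $b\ge3$. The other two are disjoint, and are contractible or empty by \eqref{eq:bands}. By van Kampen's theorem the fundamental group of the union is free. Its abelianization is zero, so it is trivial.

Now take a loop in $N_\eta\setminus X$, and choose $0<\eta'<\eta$ so that it lies in $N_{\eta'}$. Extend it to a map $\Phi$ from the disk $\Delta$ to $\R^b\setminus X$. The map
\[
x\mapsto\pi(x)+\min\{1,\eta'/\delta(x)\}\,(x-\pi(x))
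\]
fixes the loop, preserves $H$, and sends $\R^b\setminus X$ into itself. After composing with it, we may assume that $\delta\circ\Phi\le\eta'$.

Let $\Delta_+=\{H\circ\Phi\ge t_2+\eta'\}$, a closed set disjoint from $\partial\Delta$. If it is nonempty, then so is the level set $\{H\circ\Phi=t_2+\eta'\}$, and $\Phi$ maps this level set into
\[
R=\{t_2<H<t_2+\eta,\ \delta<\eta\}\subset N_\eta\setminus X.
\]
By \eqref{eq:bands}, $R$ is a contractible open subset of $\R^b$, and hence an absolute extensor for metric spaces. We may therefore redefine $\Phi$ on $\Delta_+$, keeping its values on the level set, so that $\Phi(\Delta_+)\subset R$. We do the same on $\{H\circ\Phi\le t_1-\eta'\}$. The rest of the disk was already mapped into $N_\eta\setminus X$, so the new map is the required null-homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We have seen that $X$ is cell-like. If $b=1$, it is a point or a closed interval, and so it is cellular. If $b=2$, it is connected and has connected complement by Alexander duality. For compact plane sets this implies cellularity, as in \cite[Corollary 9.5]{MT}. If $b\ge3$, Lemma \ref{lem:loops} verifies the hypothesis of Theorem \ref{thm:criterion}.
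\end{proof}

\section{Conclusion and Future Work}

Theorem \ref{thm:main} settles the cellularity question of Milnor and Tresser in every degree and for both shapes. It also gives a new proof that the isentropes of $\cP$ are connected. The only rigidity used is Teichm\"uller's uniqueness theorem for finitely many points on the sphere. Attracting and parabolic cycles need no separate analysis, because every marked cycle is repelling and the critical values are never required to have finite orbits.

The theorem has two limits. First, cellularity does not imply contractibility. We do not claim that an individual isentrope is contractible, as was conjectured in \cite{BvS}, but only that it has arbitrarily small neighborhoods that are cells. Second, for the noncompact family $\cP^\circ$ our result concerns open intervals of entropy, and it does not recover the connectedness of single isentropes of $\cP^\circ$ proved in \cite{BvS}.

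It is natural to ask for the same conclusions on each face of $V$, where some critical points coincide or some critical values equal $0$ or $1$, and for the multi-interval families of \cite{Ko}. The map $\Theta$ preserves these faces, so the proof of Theorem \ref{thm:face} carries over to them. What is missing is a substitute for the exposed index in Proposition \ref{prop:remove}, since on a face the corresponding critical value may not be free to move.

\end{document}
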